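# Inverted state sums converge exactly on fibered classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Park's inverted state sum for an oriented link can be made to converge in a positive cohomology class if and only if that class is fibered. This settles conjectures of Orland–San Martín Suárez–Saunders-A'Court–Svoboda and of Passaro–San Martín Suárez. It constructs the Gukov–Manolescu series for every fibered knot and every fibered face. For fibered links we also compute the series at roots of unity and identify its leading coefficient with the Hopf invariant. The main topological step solves another open problem: every open book of $S^3$ can be braided.

## 1. Introduction

Gukov and Manolescu [GM] conjectured that the Melvin–Morton–Rozansky expansion
$$\frac1{\Delta_K(x)}+\sum_{j\ge1}\hbar^j\frac{P_j(x)}{\Delta_K(x)^{2j+1}}\tag{1}$$
of the colored Jones polynomials resums to a series in $x$ and $q=e^\hbar$ with integer coefficients. Park [P1] attached a formal state sum $Z$ to a braid word $\beta$ with a sign decoration $\iota$. He proved that $Z$ resums (1) whenever it converges. The pair $(\beta,\iota)$, and the knot, are then called *nice*, and $F_K=(x^{1/2}-x^{-1/2})Z$.

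Passaro and San Martín Suárez [PS] extended this to links, where convergence depends on a direction. Call $\phi\in H^1(S^3\setminus L;\mathbb Z)$ *positive* if its values $m_1,\dots,m_\ell$ on the oriented meridians are positive, and give the variable $x_i$ degree $m_i$. Call $(\beta,\iota)$ *$\phi$-nice* if only finitely many states contribute below any given degree. The definition in [PS, §2.7] is the case $\phi=(1,\dots,1)$. The criterion in [PS, §4.1] and the examples there allow any positive $\phi$.

It was conjectured in [OSSS] that a knot is nice exactly when it is fibered, and in [PS] that the directions of convergence are exactly the fibered faces. The best previous results were the following.

* Homogeneous braid closures are nice [P1].
* By computer search, so are the fibered knots with at most 12 crossings [OSSS], and the fibered faces of prime two- and three-component links with at most 10 crossings [PS].
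* Nice implies fibered for alternating links [PS].
* Park [P2] defined a count of flow loops for every fibered knot, and showed that it resums (1) for homogeneous braid closures.

We prove both directions in general.

**Theorem A.** *Let $L\subset S^3$ be an oriented link and $\phi$ a positive class. There is a $\phi$-nice pair $(\beta,\iota)$ with closure $L$ if and only if $\phi$ is fibered. In particular, a knot is nice if and only if it is fibered.*

Combining this with Park's theorem proves the Gukov–Manolescu resummation conjecture for fibered knots, in the stronger form of [P2, Conjecture 1.4].

**Corollary 1.** *For every fibered knot there is a unique $Z_K\in\mathbb Z[q^{\pm1}][[x]]$ whose expansion at $q=e^\hbar$ is (1), expanded at $x=0$.*

For $\ell\ge2$, a $\phi$-nice pair defines an invariant $F_L^{(2v)}$, where $v$ is the vertex of the Newton polytope of $\Delta_L$ that minimizes $\phi$ [PS, §4.1]. The fibered classes fill the open cones over the fibered faces [T], and on these cones the Alexander and Thurston norms agree [Mc]. So Theorem A gives the correspondence conjectured in [PS], with "positively exposed" understood in the dual Thurston polytope.

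**Corollary 2.** *The pair $(L,2v)$ is nice if and only if $2v$ is a fibered vertex of the dual Thurston polytope at which some positive class is uniquely minimized. Every fibered face arises in this way for a suitable orientation of $L$.*

The main step in the proof of Theorem A is purely topological.

**Theorem B.** *Let $\theta:S^3\setminus L\to S^1$ be a fibration representing a positive class. There is an unknot $O$ that is a braid axis for $L$ and is positively transverse to the fibers of $\theta$.*

For $\phi=(1,\dots,1)$, this says that every fibered link is the closure of a generalised exchangeable braid. By [R] and [B, Theorem 1.1], every open book of $S^3$ is then braided, and every fibered link is the closure of a P-fibered braid. This was an open problem, related to a question of Montesinos and Morton [MM]. It was known for braid index at most 3 [B], and for canonically fibered links and certain connected sums and cables [BH].

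Finally, let $Z_L(x,q)$ be the one-variable series of a fibered link $L$. Let $b$ be the first Betti number of its fiber and $\lambda(L)$ its Hopf invariant.

**Theorem C.** *For every fibered link and every $\zeta=e^{2\pi i/p}$ with $p\geq 2$,*
$$Z_L(x,\zeta)=(-1)^{\ell-1}\,\mathrm{ADO}_p\big(L;(\zeta x)^{-1}\big)\,Z_L(x^p,1).\tag{2}$$
*Moreover,*
$$Z_L(x,q)=\pm q^{\,b/2-\lambda(L)}x^{b/2}+\text{higher powers of }x.\tag{3}$$

For knots $Z_K(x,1)=1/\Delta_K(x)$, so (2) proves the conjecture of [GHNPPS] for fibered knots. Formula (3) was conjectured in [OSSS] and [PS, §4.3], where it was proved for homogeneous braids and checked in tables. It shows that the colored Jones polynomials determine the Hopf invariant of every fibered knot:
$$\lambda(K)=g(K)-\lim_{x\to0}P_1(x)/\Delta_K(x)^2 .$$
We do not address the Maslov grading formula of [PS] for the other fibered faces, or the equality with Park's flow loop count.

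## 2. The state sum and its degree

We follow [PS, §2.7]. Braids run upward. A *segment* is an edge of the closed braid diagram, and $b_1,\dots,b_n$ are the bottom segments from left to right. The *weight* of a strand is the value of $\phi$ on its meridian.

At a crossing of sign $\epsilon$, let $o,o'$ be the incoming and outgoing over-segments. Let $l,r$ be the under-segments in the left and right positions. Thus $r$ is incoming if $\epsilon=1$ and outgoing if $\epsilon=-1$. Write $m_o,m_u$ for the weights of the over- and understrand, and $x_o,x_u$ for their variables.

An *inversion datum* $\iota$ gives each segment a sign so that every crossing is of one of two types.

* *Ordinary:* each strand keeps its sign.
* *Special:* the overstrand changes from $-$ to $+$, and the understrand from $+$ to $-$.

The *ground state* $s_0$ is $0$ on $+$ segments and $-1$ on $-$ segments. A *state* is an integer labelling $s$ that is nonnegative exactly on the $+$ segments and has $s(b_1)=s_0(b_1)$. It must also satisfy
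$$k:=s(o)-s(o')=\epsilon\,(s(l)-s(r))\tag{4}$$
at every crossing, with $k\ge0$ at ordinary crossings.

Let $i,j,i',j'$ be the bottom-left, bottom-right, top-left and top-right labels. A positive crossing contributes
$$R=q^{jj'+\frac{j+j'+1}2}\,x_o^{\frac{i'+j+1}4}x_u^{\frac{3j'-i+1}4}\binom{i}{j'}_q\,(q^{j+1}x_u;q)_{i-j'} .\tag{5}$$
Here $\binom{i}{j'}_q$ means $\binom i{i-j'}_q$ if $j'<0$, and $(a;q)_k=(a;q)_\infty/(aq^k;q)_\infty$. For a negative crossing, exchange left and right and invert $q,x_o,x_u$. Rational functions are expanded at $x_u=0$. Then
$$Z=\pm\sum_sP(s),\qquad P(s)=\prod_{a=2}^n x_{b_a}^{-1/2}q^{-1/2-s(b_a)}\prod_{\text{crossings}}R,$$
where $x_{b_a}$ is the variable of the component containing $b_a$, and the overall sign is determined by $\iota$. Let $\deg s$ be the lowest degree in $P(s)$.

**Lemma 2.1.** *Put $\delta=s-s_0$. Then*
$$\deg s-\deg s_0=\sum_{\text{crossings}}\epsilon\, m_o\,\delta(r).$$

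*Proof.* Let $a,a'$ be the weights of the strands entering a crossing from the left and from the right. The Pochhammer symbol has lowest degree $0$ at a positive crossing and $-m_uk$ at a negative one. In both cases (5) has lowest degree
$$\epsilon\,\frac{aj+a'j'}2+\epsilon\,\frac{a+a'}4+\frac{(m_o-m_u)k}4 .$$
For any function $f$ on segments, the incoming minus the outgoing values of $fs$ sum to zero over all crossings. Taking $f$ to be the weight gives $\sum(m_o-m_u)k=0$. Taking $f$ to be the total weight to the left of the segment gives
$$\sum(aj-a'j')=0.\tag{6}$$
Add half of (6) to the degree. Up to a constant, a positive crossing now contributes $aj=m_os(r)$, and a negative one contributes $-a'j'=-m_os(r)$. ∎

A *height function* $h$ assigns a real number to each end of each segment, subject to two conditions.

* **(H1)** At every crossing, $h(o)=h(o')$, $h(r)=h(l)+m_o$ and $h(l)\ge h(o)$. At special crossings $h(l)=h(o)$.
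* **(H2)** The upward increment $\Delta h(e)$ along a segment $e$ is zero if $e$ is in the leftmost position. Otherwise it is nonzero and has sign $\iota(e)$.

**Lemma 2.2.** *If a height function exists, then $(\beta,\iota)$ is $\phi$-nice and $s_0$ is the only state of least degree.*

*Proof.* Put $\kappa=\delta(o)-\delta(o')$ at each crossing. Summation by parts and (4) give
$$\sum_e\delta(e)\Delta h(e)=\sum_{\text{crossings}}\big[(h(o)-h(l))\kappa+\epsilon m_o\delta(r)\big].$$
At ordinary crossings $\kappa\geq0$, and at special ones $h(o)=h(l)$. Lemma 2.1 therefore gives
$$\deg s-\deg s_0\ \ge\ \sum_e|\delta(e)|\,|\Delta h(e)| .$$
So a bound on the degree bounds $\delta$ outside the leftmost position. The remaining values are determined by these, since $\delta(b_1)=0$ and the sum of $\delta$ across the braid is the same at every level. ∎

## 3. Nice classes are fibered

Let $(\beta,\iota)$ be $\phi$-nice. Every segment other than $b_1$ meets a crossing, since otherwise its label could vary without changing the degree.

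Direct the $+$ segments upward and the $-$ segments downward. At an ordinary crossing, one over-segment and one under-segment point in. At a special crossing, the two under-segments point in.

Form a directed graph whose vertices are the segments. Draw an arrow $e\to f$ when $e$ points into a crossing and $f$ points out of it. Omit the arrow from the understrand to the overstrand at each ordinary crossing. Give an arrow cost $m_o$ if it enters through $r$, cost $-m_o$ if it leaves through $r$, and cost $0$ otherwise.

Let $C$ be a simple directed cycle avoiding $b_1$. For each $N\geq0$, the labelling $s_0+N\iota\mathbf 1_C$ is a state. Indeed, (4) is conservation of flow, and the omitted arrows ensure $k\geq0$. By Lemma 2.1 its degree is $\deg s_0+N\operatorname{cost}(C)$. Hence every such cycle has positive cost. This remains true after adding a loop of cost $m_u$ at each over-segment of each special crossing. Consequently, the cost of a directed path avoiding $b_1$ tends to infinity with its length.

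The link group has Wirtinger generators $g_e$ satisfying
$$g_o=g_{o'},\qquad g_og_r=g_lg_o,$$
and $\phi(g_e)$ is the weight of $e$. (With the opposite convention, invert all generators and replace $\phi$ by $-\phi$.)

In the Cayley graph, define the height of an edge to be the smaller value of $\phi$ at its endpoints. The second relation is a square with edges $g_o,g_l,g_r,g_o$ at heights $c,\ c,\ c+m_o,\ c+m_u$. Let $f\neq b_1$, and use a relation at the crossing out of which $f$ points. It replaces a $g_f$-edge of height $c$ by a path with the same endpoints. Each edge of this path is a $g_e$-edge of height at least $c+\operatorname{cost}(e\to f)$, for some arrow $e\to f$.

Take a path joining two vertices of $\{\phi\ge0\}$, and apply this replacement repeatedly to all edges not labelled $g_{b_1}$. Eventually all such edges have nonnegative height. Each maximal run of $g_{b_1}$-edges then has both endpoints in $\{\phi\geq0\}$. After cancellation the run is monotone, so it also lies in $\{\phi\geq0\}$.

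Thus $\{\phi\ge0\}$ spans a connected subgraph. This says that $\phi$ belongs to the Bieri–Neumann–Strebel invariant of the link group. For compact 3-manifolds, the integral classes in this invariant are exactly the fibered ones [BNS, Theorem E]. This proves the "only if" part of Theorem A.

## 4. Proof of Theorem B

Rescale $\phi$ to be primitive, so that the fibers of $\theta:S^3\setminus L\to\mathbb R/\mathbb Z$ are connected. Choose a tubular neighborhood $V$ of $L$ with meridional coordinate $\mu$ and longitudinal coordinate $z$, in which $\theta=m_i\mu+k_iz$. An arc is *level* if $\theta$ is constant on its interior. In particular, radii of meridian discs are level.

### 4.1. Rectangular position

A *level tube* is a thin neighborhood $\gamma\times D^2$ of a level arc $\gamma$ properly embedded in the exterior of $V$, chosen so that each $\gamma\times\{\mathrm{pt}\}$ is level. Its two *feet* are small rectangles in $\partial V$.

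Let $W$ be either $V$ or a disjoint union of solid cylinders $\{z_0\le z\le z_1\}\subset V$. Let $H$ be obtained from $W$ by attaching disjoint level tubes. By sliding the feet along level curves and thinning the tubes, we always arrange that each meridian meets at most one foot. Put $A=\partial H\cap\partial V$.

Let $G\subset\partial H\setminus L$ be a circle or a trivalent graph. An isotopy in $\partial H\setminus L$ puts it in the following *rectangular position*.

* $G$ misses the end discs of the cylinders and meets the tubes in arcs $\gamma\times\{\mathrm{pt}\}$.
* $G\cap A$ consists of level and meridional segments. The maximal meridional segments are proper arcs of distinct meridians, in the interior of $A$.
* Every vertex is interior to a meridional segment, with at most one vertex on each.

To achieve this, push $G$ off the end discs, push its vertices and twisting out of the tubes, and approximate the rest by a generic staircase.

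Mark an interior point of each meridional segment, choosing the vertex if there is one. Each meridian of $W$ meets $A$ in a connected set. So there is a 1-manifold $\Lambda\subset A$ that meets every meridian of $W$ exactly once, passes through all marked points, and is transverse to the level segments of $G$. We call it a *section* for $G$.

### 4.2. A bridge ball made of level tubes

A ball $B\subset S^3$ is a *bridge ball* for $L$ if $L$ meets both $B$ and its complement in trivial tangles.

**Lemma 4.1.** *There is a bridge ball that is a union of solid cylinders and level tubes.*

*Proof.* Choose disjoint arcs cutting a fiber $\Sigma$ into a disc. Let $H$ be the union of $V$ and level tubes around these arcs. It is a handlebody. Its complement is also a handlebody, since cutting the complement along the remaining disc of $\Sigma$ gives $\Sigma\times I$.

By Waldhausen's theorem [W], every Heegaard splitting of $S^3$ is standard. So we may write $S^3=\mathbb R^3\cup\{\infty\}$ and $H=Q\times[-1,0]$, where $Q$ is a disc with holes in the sphere $P=(\mathbb R^2\times0)\cup\{\infty\}$. Let $G\subset Q$ be the union of $\partial Q$ with arcs making it connected.

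Move $(P,G)$ by an isotopy preserving $H$ so that $G$ is rectangular and has a meridional segment on each component of $\partial V$. Let $\Lambda$ be a section for $G$. It is a link isotopic to $L$, and each of its components meets $G$. Choose a tree $T\subset G$ that contains $G\cap\Lambda$ and has all its endpoints on $\Lambda$.

*A regular neighborhood $N(T)$ is a bridge ball for $\Lambda$.* The inner tangle is a boundary sum of balls, each containing one short unknotted arc, so it is trivial.

For the outer tangle, push $\Lambda\cap Q$ slightly above $P$, keeping $\Lambda\cap G$ fixed. The disc $P\setminus N(T)$ now misses $\Lambda$ and cuts the outer ball into two balls. The arcs in the upper ball lie on a push-off of $Q$. The arcs in the lower ball lie on $\partial H\setminus Q$, which is parallel to $Q$ through $H$. In each ball these parallelisms give disjoint bridge discs. So the outer tangle is a boundary sum of two trivial tangles, and is trivial.

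*Levelling the tree.* Slide $\Lambda$ radially onto $L$. The track of this motion meets $T$ only at its start, so we may drag $T$ along at the points of $T\cap\Lambda$. At a point on a level segment, drag within the fiber containing it. At a marked point, drag within the meridian disc, so that each half of the meridional segment that belongs to $T$ becomes the radius through its far endpoint. A level edge starting at the marked point is extended by a radius.

Every meridional segment was marked, so none remains. We obtain a tree whose vertices lie on $L$ and whose edges are level. After shrinking $V$, its regular neighborhood is a union of short solid cylinders and level tubes. ∎

### 4.3. Threading

The last step adapts Morton's threading of link diagrams [Mo]. Let $B$ be the ball of Lemma 4.1 and $S=\partial B$. The outer arcs of $L$ are simultaneously parallel to disjoint arcs on $S$. Choose a circle $O\subset S$ that crosses each of these once and separates their initial points from their terminal points.

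There is then a fibration $t:S^3\setminus O\to\mathbb R/\mathbb Z$ with disc fibers $D_t$ such that
$$S=D_0\cup O\cup D_{1/2},\qquad B\setminus O=\{1/2\le t\le1\},$$
and $t$ increases from $0$ to $1/2$ along every outer arc. Orient $O$ as the boundary of $D_t$.

Move $O$, together with $t$, into rectangular position, and choose a section $\Lambda$ for it. Extend each arc of $\Lambda$ by radii in the two end discs of its cylinder. Replace each inner arc of $L$ by the resulting arc on $S$. At each crossing with $O$, push this arc slightly off $S$, according to the following rule.

1. If it passes from $D_{1/2}$ to $D_0$, push it into $B$.
2. If it passes from $D_0$ to $D_{1/2}$, push it out of $B$.

Call the resulting link $L'$. Along each of its components, $t$ is weakly increasing and nonconstant. After a small perturbation, $L'$ is therefore a closed braid with axis $O$.

If every push had been into $B$, radial sliding would carry $L'$ to $L$ in the complement of $O$. So $L'\cup O$ differs from $L\cup O$ by one crossing change at each crossing of type 2. Slide $L'$ radially back to $L$, dragging $O$ to an unknot $O'$. At each crossing of type 2, an arc of $O$ is replaced by an arc that runs in along a radius, goes round $L$, and returns along a radius.

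We determine the directions by linking numbers. Changing an inward push to an outward push changes $\operatorname{lk}(L,O)$ by $-1$ at a crossing of type 1, and by $+1$ at a crossing of type 2. At a crossing on a meridional segment, the same change replaces the segment by the complementary arc of the meridian. This increases the linking number exactly when $\mu$ decreases along the segment.

Hence the meridional segments along which $\theta$ decreases are exactly those of type 2. All of them are replaced by arcs along which $\theta$ is weakly increasing. The other meridional segments are unchanged. A type 2 crossing on a level segment inserts a positive meridian.

So $\theta$ is weakly increasing along $O'$. Its total increase is $\sum m_i\operatorname{lk}(L_i,O')>0$, and a small perturbation makes it strictly increasing. Since $(L,O')$ is isotopic to $(L',O)$, the unknot $O'$ is also a braid axis for $L$. This proves Theorem B. ∎

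## 5. A movie of chords

Let $O$ be as in Theorem B and let $X$ be the exterior of $L\cup O$. Both $t$ and $\theta$ are fibrations of $X$. The fiber $P_t$ of $t$ is a disc with $n$ holes, and each hole $A$ has a weight $m_A$. Put $M=\sum_Am_A$.

We take both fibrations to be linear on the boundary. The torus around $O$ then has coordinates $(t,y)$ with $y\in\mathbb R/M\mathbb Z$ and $\theta\equiv y \pmod 1$. The curves $y=\text{const}$ are meridians of $O$.

Perturb $\theta$ in the interior so that the family $\theta_t=\theta|_{P_t}$ is generic in the sense of Cerf [C]. Outside finitely many times, $\theta_t$ is Morse with distinct critical values. We call these times *regular*. At each other time there is either one birth or death, or one transverse crossing of two critical values. Since $d\theta\ne0$, **every critical value moves with nonzero speed**.

A *leaf* is a component of a level set of some $\theta_t$. Orient the leaves to enter through the outer boundary and exit through the holes. A leaf has equally many entrances and exits. We will use the following fact.

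$(*)$ *A simple closed curve in a leaf bounds a disc in $P_t$, and also a disc in its $\theta$-fiber.*

Indeed, the integral of $d\theta$ over the curve is zero. Up to sign it is the total weight of the enclosed holes, so there are none. The curve is thus null-homotopic in $X$, and fibers of $\theta$ are $\pi_1$-injective.

If a leaf has exactly two entrances, call this pair of points a *chord*. For ordinary open books, the next proposition is close to Rampichini's analysis [R].

**Proposition 5.1.**

1. *A leaf with one entrance contains an arc from that entrance to a hole. The homotopy class of this arc is well defined and locally constant in $(t,y)$.*
2. *The chords rotate rigidly and strictly monotonically, except at finitely many slides. At a slide, two chords collide as $\{a,b\},\{a,c\}$ and separate as $\{a,b\},\{b,c\}$. The persisting chord and the sliding chord each keep their direction of rotation.*
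3. *At a regular time, the chords are realized by disjoint arcs dividing the disc into $n$ regions, each with one hole. The region of the hole $A$ meets the outer circle in a set $J_A$ of length $m_A$.*

*Proof.* Every leaf has arbitrarily small neighborhoods in $X$ that are unions of leaves. Together with $(*)$, this proves (1).

For (2), consider a leaf with $d\geq2$ entrances and $\sigma\le2$ saddles. Its first Betti number is $\sigma+1-d$, so there are four cases.

*One saddle.* The chord persists and moves with the critical value.

*Two saddles, $d=2$, with a loop at one saddle.* At nearby times, the leaf through the other saddle has two entrances, and no other nearby leaf does. The chord moves with that saddle.

*Two saddles, $d=2$, forming a bigon.* By $(*)$, the four legs lie outside the bigon. Suppose that $\theta$ is larger just inside the bigon; the other case is symmetric. Let $c_1(t),c_2(t)$ be the two critical values. Nearby there is exactly one chord, at level $\min(c_1,c_2)$, and the bigon splits off as a circle at levels just above $\max(c_1,c_2)$.

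Suppose that $c_1'$ and $c_2'$ had opposite signs. Fix a level slightly above their common value. At this level the circle exists for a short interval of $t$, and at each end of the interval it merges with an arc reaching $\partial X$. So in the $\theta$-fiber, both sides of the circle are joined to the boundary without crossing it. This contradicts $(*)$. The signs therefore agree, and $\min(c_1,c_2)$ is strictly monotone.

*Two saddles, $d=3$.* The leaf is a tree. One saddle has two entrance legs $a,b$, and the other has one entrance leg $c$. At nearby times the first saddle gives the chord $\{a,b\}$. The second gives $\{a,c\}$ or $\{b,c\}$, according to the sign of the difference of the critical values. This sign changes, so we have a slide.

For (3), realize each chord by the two incoming separatrices of its saddle. Following leaves gives a length-preserving bijection, away from finitely many points, from the outer circle to the boundaries of the holes. In each region, glue the boundary arcs into a circle by collapsing its chords. The leaves entering next to the two ends of a chord, on the same side of it, exit next to the same outgoing separatrix. So the bijection extends to a homeomorphism from these circles to the $n$ hole boundaries. This proves (3). ∎

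## 6. From the movie to a nice braid

Choose a base point on the outer circle that is not a chord endpoint at the time of any slide. Cut the circle there to obtain $[0,M]$. An *event* is a slide, or the passage of a chord endpoint through the base point. There are finitely many events.

We name regions by their holes. Let $I_A$ be the convex hull of $J_A$. These intervals are nested or disjoint. The *outer* region, which contains the base point, has $I_A=[0,M]$, and we give it the sign $+$. For any other region, the endpoints of $I_A$ form a chord. We give it the sign $+$ or $-$ according as this chord moves up or down.

An ordering of the regions is *admissible* if $A$ precedes $B$ whenever $I_A\supsetneq I_B$. The outer region is always first. Given an admissible ordering, define
$$h_A=\sum_{B\text{ before }A}\big|J_B\cap[0,\min I_A]\big| \;=\;\min I_A-\sum_{\substack{B\text{ after }A\\ I_B\text{ below }I_A}}m_B .\tag{7}$$
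The outer region has $h_A=0$. For any other region, the second formula shows that $h_A$ moves with $I_A$, as long as the ordering is fixed and no event occurs.

### 6.1. The word, the signs and the heights

We follow the movie from a regular time $t=0$ to $t=1$, maintaining an admissible ordering. We draw one strand for each region, placed from left to right in this order and labelled with its sign and with $h_A$.

**Reordering.** Any two admissible orderings differ by exchanges of adjacent regions $A,B$ with disjoint intervals. Say $I_A$ is below $I_B$. Record the exchange as a crossing with $A$ over $B$. Both strands keep their signs.

By (7), $h_A$ is unchanged, and $h_B$ is larger by $m_A$ when $B$ is on the right. When $B$ is on the left, $h_B\ge h_A$. So this is an ordinary crossing satisfying (H1). We perform all such exchanges at distinct regular times that are not events.

**Events.** A slide involves three points $y_1<y_2<y_3$. Let $A$ and $B$ be the regions adjoining the triangle $y_1y_2y_3$ along $y_1y_2$ and $y_2y_3$. The slide passes between two rows of the following table.

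| | $I_A$ | $I_B$ | allowed order |
|---|---|---|---|
| (i) | $[y_1,y_2]$ | $[y_2,y_3]$ | $AB$ or $BA$ |
| (ii) | $[y_1,y_3]$ | $[y_2,y_3]$ | $AB$ |
| (iii) | $[y_1,y_2]$ | $[y_1,y_3]$ | $BA$ |

A passage through the base point is a transition between (ii) and (iii), with $[y_1,y_3]=[0,M]$.

Before the event, reorder so that the other regions whose intervals contain $[y_1,y_3]$ come first, then $A$ and $B$, and then the rest. Let $c$ be the total length in $[0,y_1]$ of the regions in the first group. At the event, in every row, (7) gives
$$(h_A,h_B)=(c,\,c+m_A)\ \text{ in the order }AB,\qquad (h_A,h_B)=(c,\,c)\ \text{ in the order }BA.\tag{8}$$
The signs and heights of all other regions are continuous through the event.

If one of the two rows is (i), use the order allowed in both rows and draw no crossing. The persisting chord belongs to the same region before and after, and so does the sliding chord. Hence the signs are unchanged, and the heights are continuous by (8).

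Between (ii) and (iii), draw a crossing with $A$ over $B$. By (8), it satisfies (H1) with $h(l)=h(o)$. The persisting interval $[y_1,y_3]$ stays in the left position and the sliding chord stays in the right position. So each *position* keeps its sign. If the two signs agree, the crossing is ordinary.

Suppose the signs differ. If we start in (ii), the upper end of $I_B$ is approaching that of $I_A$. If we start in (iii), the lower end of $I_A$ is approaching that of $I_B$. In both cases $A$ has sign $-$ and $B$ has sign $+$ before the event. The overstrand thus changes from $-$ to $+$, and the understrand from $+$ to $-$. The crossing is special.

At the end of the movie, return to the initial ordering. We obtain a braid word $\beta$, an inversion datum $\iota$, and a function $h$ satisfying (H1). Every segment lasts a positive time, so (H2) holds as well. By Lemma 2.2, $(\beta,\iota)$ is $\phi$-nice. Note also that $\iota(b_1)=+$.

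### 6.2. The closure of $\beta$ is $L$

Model the disc on the rectangle $[0,n+1]\times[0,M]$. Its right side is the cut-open outer circle, and its other three sides collapse to the base point.

Choose a point $y_A$ in the interior of each $J_A$, and let $p_A$ be the position of $A$ in the ordering. The arcs from the points $y_A$ given by Proposition 5.1(1) are disjoint and cut $P_t$ into a disc. So they determine, up to isotopy relative to the outer boundary, an identification of $P_t$ with the model in which the hole $A$ is at $(p_A,y_A)$ and its arc is horizontal. We follow this identification through three kinds of change.

*Advancing $t$ with the points $y_A$ fixed.* By Proposition 5.1(1) the arcs change by isotopy, also across an event. So the holes in the model do not move.

*Changing $y_A$ within $J_A$ at a regular time.* For each non-outer region $B$, draw its chord as three sides of the rectangle $[p_B-\frac12,n+1]\times I_B$. By admissibility these chords are disjoint and miss all the horizontal arcs. They are therefore isotopic to the true chords. Moving the hole $A$ vertically to the new value of $y_A$ keeps it in its region. That region has only one hole, so the new horizontal arc is isotopic to the true one. This motion creates no crossing in the projection that forgets $y$.

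*Exchanging two adjacent regions.* The two holes move horizontally past each other. Viewed from $y=-\infty$ with $t$ upward, the one with the smaller value of $y$ passes in front. This is the crossing we drew.

These motions make up the monodromy of $P_t$, and their diagram is $\beta$. The boundary is trivialized by meridians of $O$, so there is no ambiguity by a full twist. Hence the closure of $\beta$ is $L$. This completes the proof of Theorem A. ∎

For knots, [OSSS] also requires every state to have nonnegative degree. This follows from Lemma 2.2 and (3), which we now prove.

## 7. Proof of Theorem C

Use the pair $(\beta,\iota)$ constructed for $\phi=(1,\dots,1)$, and set all variables equal to $x$. Let $w$ be the writhe of $\beta$. Put $E=w-n+1$, so that $E\equiv\ell-1\pmod 2$. Take $\zeta^{1/2}=v=e^{\pi i/p}$.

**Factorization.** Write a state as $s=\bar s+p\hat s$ with $0\le\bar s<p$, and use the same notation for all integers. We have
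$$\binom ik_\zeta=\binom{\bar i}{\bar k}_\zeta\binom{\hat i}{\hat k},\qquad(\zeta^{j+1}x;\zeta)_k=(\zeta^{\bar j+1}x;\zeta)_{\bar k}\,(1-x^p)^{\hat k}.\tag{9}$$
The first identity is the $q$-Lucas theorem, which also holds for negative arguments [FS]. It shows that $P(s)$ vanishes at $q=\zeta$ unless $\bar s(o)\ge\bar s(o')$ at every crossing.

Assume these inequalities. At each crossing, the sum of $\bar s$ across the braid then either stays the same or drops by $p$. The braid is closed, so the sum never drops. Thus $\bar s$ and $\hat s$ both satisfy (4). Here $\hat s$ is a state for $\iota$, and $\bar s$ is a state for the all-$+$ datum with labels less than $p$. Conversely, every such pair gives a state $s$.

By (5) and (9),
$$R(s;x,\zeta)=(-1)^{\hat j+\hat j'}x^{-\epsilon p/2}\,R(\bar s;x,\zeta)\,R(\hat s;x^p,1).$$
The signs multiply to $1$ by (6). Let $Z^{<p}$ be the finite sum of the $P(\bar s)$. Including the closing factors, we obtain
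$$Z_L(x,\zeta)=x^{-pE/2}\,Z^{<p}(x,\zeta)\,Z_L(x^p,1).\tag{10}$$

**The finite sum.** We use the normalization of [LV2]. The polynomial $\mathrm{ADO}_p(L;T)$, with $T=\zeta^\nu$, is the framing-corrected invariant of the $p$-dimensional module of generic highest weight $\nu$ over unrolled quantum $\mathfrak{sl}_2$. This module has a basis with
$$\mathsf He_i=(\nu-2i)e_i,\qquad \mathsf Ee_i=[i]_v\,e_{i-1},\qquad \mathsf Fe_i=[\nu-i]_v\,e_{i+1}.$$
The braiding is the flip composed with
$$v^{\mathsf H\otimes \mathsf H/2}\sum_{k<p}v^{k(k-1)/2}\frac{(v-v^{-1})^k}{[k]_v!}\,\mathsf E^k\otimes \mathsf F^k .$$
Put $x^{1/2}=v^{-\nu-1}$, so that $T=(\zeta x)^{-1}$. Substitution shows that the matrix entries of the braiding are
$$v^{\nu^2/2+\nu}\cdot v^{(i^2+j^2-i'^2-j'^2)/2}\cdot R,$$
with $R$ as in (5). Park's negative crossing matrix is the inverse of $R$, and the middle factors cancel around the closed braid.

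The twist acts by $v^{\nu^2/2+(1-p)\nu}$. The pivotal element $v^{(1-p)\mathsf H}$ acts on $e_i$ by $v^{-p\nu}x^{-1/2}\zeta^{-1/2-i}$. Therefore
$$\mathrm{ADO}_p(L;T)=v^{p\nu E}Z^{<p}(x,\zeta)=(-1)^{\ell-1}x^{-pE/2}Z^{<p}(x,\zeta).$$
Together with (10), this proves (2).

**The leading term.** By Lemma 2.2, the lowest term of $Z_L$ comes from the ground state alone. So it has the form $\pm q^\alpha x^d$ with $\alpha,d\in\frac12\mathbb Z$.

López Neumann and van der Veen proved that the highest term of $\mathrm{ADO}_p(L;T)$ for a fibered link is $\zeta^{-\lambda(L)}T^{b(p-1)/2}$ ([LV1]; see [LV2, Corollary 1] for this normalization). Compare lowest terms in (2), using $b\equiv\ell-1\pmod2$. This gives
$$\zeta^\alpha x^d=\zeta^{\,b/2-\lambda(L)}\,x^{\,pd-b(p-1)/2}$$
for every $p\ge2$. Hence $d=b/2$ and $\alpha=b/2-\lambda(L)$, which is (3). ∎
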